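\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\per}{\mathrm{Per}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}

\title{Stripes or bubbles: isotropic local/nonlocal minimization problems\\ with volume constraint in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider planar functionals in which the Euclidean perimeter competes with an isotropic repulsion, at arbitrary volume fraction and arbitrary coupling. The repulsion is any superposition of Yukawa kernels, which includes the Coulomb, Riesz and dipolar thin film interactions. We prove that periodic stripes have strictly less nonlocal energy than any other pattern with the same volume fraction and perimeter, unless that pattern contains a bubble, that is, a bounded component of the minority phase. Hence, at every density, stripes can lose only to patterns with bubbles. For the Ohta--Kawasaki energy we obtain explicit and nearly matching bounds for the ground state energy at all densities, and we show that bubbles occur with positive density at volume fractions up to $0.35$. The same comparison principle determines the optimal isolated bubble. For every Riesz kernel $|x|^{-s}$, $0<s<2$, disks are the only minimizers of the energy per unit area. For $0<s\le1$ we prove the planar liquid drop conjecture: disks are the only minimizers up to the fission threshold, and no minimizer exists beyond it.
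\end{abstract}

\section{Introduction}

Let $T$ be a flat two-dimensional torus, $J>0$, and let $\sigma\neq0$ be a nonnegative measure on $[0,\infty)$ with $\int(1+\lambda^2)^{-1}\dd\sigma<\infty$. For $E\subset T$ with $|E|=\alpha|T|$ consider the functional
\begin{equation}\label{eq:F}
\F(E)=\frac{J\,\per(E)+N(E)}{|T|},\qquad N(E)=\int N_\lambda(E)\dd\sigma(\lambda),
\end{equation}
where $\per$ is the Euclidean perimeter and
\[
N_\lambda(E)=\int_T(\chi_E-\alpha)\,(\lambda^2-\Delta)^{-1}(\chi_E-\alpha)\dd x .
\]
The following models are of this form.
\begin{itemize}
\item $\sigma=\delta_0$ gives the sharp interface Ohta--Kawasaki energy \cite{OK}, and $\sigma=\delta_\lambda$ its screened version.
\item $\dd\sigma=\frac2\pi(1-\cos h\lambda)\dd\lambda$ gives the multiplier $(1-e^{-h|k|})/|k|$ of a perpendicularly magnetized film of thickness $h$, whose kernel has the dipolar decay $|x|^{-3}$.
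\item $\dd\sigma=\lambda^{p-1}e^{-\tau\lambda}\dd\lambda$, with $p,\tau>0$, gives a kernel decaying like $|x|^{-p}$. For $p<2$ one may take $\tau=0$, which gives the Riesz kernel.
\end{itemize}
When the kernel $K$ is integrable, $N(E)$ equals $-\frac12\iint|\chi_E(x)-\chi_E(y)|K(x-y)$ up to a constant. Thus \eqref{eq:F} is the isotropic counterpart of the functional studied in \cite{DRvol}. Exchanging the two phases, we always assume $\alpha\in(0,1/2]$.

For the $1$-perimeter and a rapidly decaying anisotropic kernel, Daneri and Runa \cite{DRvol} proved that near the critical coupling the minimizers with a prescribed volume fraction are stripes. For the Coulomb and dipolar interactions one expects instead that stripes give way to droplets as $\alpha$ decreases \cite{OK,NV}. The purpose of this paper is to prove an exact comparison with stripes which holds for all these models, on both sides of such a transition.

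We say that $E$ is \emph{regular} if it is bounded by finitely many disjoint $C^2$ Jordan curves. Minimizers of $\F$ are regular (Proposition~\ref{prop:reg}). A \emph{bubble} of $E$ is a connected component of $E$ whose lifts to $\R^2$ are bounded, and $\nu(E)$ is the number of bubbles. Bounded components of the complement are not counted. The periodic stripes with volume fraction $\alpha$ and perimeter $\rho$ per unit area are
\[
S_{\alpha,\rho}=\bigcup_{k\in\Z}\Big(\frac{2k-\alpha}{\rho},\frac{2k+\alpha}{\rho}\Big)\times\R ,
\]
and $n(\alpha,\rho)$ denotes their nonlocal energy per unit area. Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $\alpha\in(0,1/2]$, let $E\subset T$ be regular with $|E|=\alpha|T|$, and set $\rho=\per(E)/|T|$. Then
\begin{equation}\label{eq:main}
N(E)\ \ge\ |T|\,n(\alpha,\rho)-C(\alpha,\rho)\,\nu(E),
\end{equation}
where $C(\alpha,\rho)\in[0,\infty)$ is the explicit constant \eqref{eq:C}, which does not depend on $T$ and vanishes for $\alpha=1/2$. Equality holds if and only if $E$ lifts to $S_{\alpha,\rho}$, up to a rigid motion.
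\end{theorem}

No parameter is assumed to be small, and the comparison pattern is the same for all kernels. In particular undulated stripes, labyrinths and networks never do better than straight stripes. Set $e_{\rm str}(\alpha)=\inf_{\rho>0}\,(J\rho+n(\alpha,\rho))$, and call \emph{optimal} the stripes which attain this value.

\begin{corollary}\label{cor:dich}
For all $T,J,\sigma$ and $\alpha\in(0,1/2]$, every regular set without bubbles satisfies $\F(E)\ge e_{\rm str}(\alpha)$, with equality only for optimal stripes. If some optimal stripes are $T$-periodic, then every minimizer of $\F$ with volume fraction $\alpha$ either consists of optimal stripes or has a bubble.
\end{corollary}

For the Ohta--Kawasaki energy we can also bound from below the energy of patterns with arbitrarily many bubbles, and show that the second alternative occurs. Let $e(\alpha)$ be the infimum of $\F$ over all flat tori and all sets of volume fraction $\alpha$. For $\eps\in[0,1]$ define
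\begin{equation}\label{eq:Theta}
\Theta_\eps=\int_{-1}^{(1-\alpha)/\alpha}\frac{Q(t)^2}{1+\eps t}\dd t,\qquad Q(t)=\min\{(1-\alpha)(1+t),\,1-\alpha-\alpha t\},
\end{equation}
and $\Theta_*=\min_\eps\Theta_\eps$. The values $\Theta_0=(1-\alpha)^2/(3\alpha)$ and $\Theta_1=\alpha-1-\log\alpha$ correspond to stripes and to a disk in a round cell.

\begin{theorem}\label{thm:OK}
Let $\sigma=\delta_0$ and $\alpha\in(0,1/2]$.
\begin{enumerate}[(i)]
\item Every regular set of volume fraction $\alpha$ satisfies $\per(E)^2N(E)\ge\Theta_*|E|^3$. Moreover
\begin{equation}\label{eq:twosided}
3\alpha\Big(\frac{J^2}{4}\Theta_*\Big)^{1/3}\le e(\alpha)\le3\alpha\Big(\frac{J^2}{4}\min\{\Theta_0,\ \Theta_1+0.0025\}\Big)^{1/3}.
\end{equation}
\item If $\alpha\le1/9$, then $\Theta_*=\Theta_1$ and the two bounds differ by less than $0.07\%$.
\item If $\alpha\le0.35$, there exists $\eta=\eta(\alpha,J)>0$ such that, on every torus, every regular set with $\F(E)\le e(\alpha)+\eta$ has at least $\eta|T|$ bubbles.
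\end{enumerate}
\end{theorem}

A numerical evaluation of \eqref{eq:Theta}, which we do not use, indicates that the gap in \eqref{eq:twosided} is largest near $\alpha=0.35$, where it is about $2\%$.

At vanishing density the question becomes that of the shape of a single bubble. For $0<s<2$ and $E\subset\R^2$ consider the liquid drop energy
\[
\E(E)=\per(E)+\int_E\int_E\frac{\dd x\dd y}{|x-y|^{s}} .
\]
Let $m_*$ be the area at which a disk has twice the energy of a disk of half its area. The liquid drop conjecture \cite{CMT,FN} states that disks minimize $\E$ at fixed area $m$ for $m\le m_*$, and that there is no minimizer for $m>m_*$.

\begin{theorem}\label{thm:drop}\leavevmode
\begin{enumerate}[(i)]
\item For every $s\in(0,2)$, the minimizers of $\E(E)/|E|$ among all sets with $0<|E|<\infty$ are exactly the disks of one radius.
\item Let $s\in(0,1]$. If $m\le m_*$, the disk is the unique minimizer of $\E$ with area $m$, up to translations. If $m>m_*$, there is no minimizer with area $m$.
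\end{enumerate}
\end{theorem}

These results do not give the whole phase diagram. We do not locate the volume fraction at which bubbles first appear, we do not prove that they form a lattice, and we leave (ii) open for $1<s<2$. The method is two-dimensional.

\subsection{Scientific context}

In one dimension, periodicity of minimizers with a volume constraint follows from convexity or reflection positivity; see \cite{GLL} and the references there. In higher dimension, exact stripes were first obtained near a critical coupling, for models with preferred directions: on the lattice in \cite{GS}, and in the continuum in \cite{GR,DR,DRvol}. Isotropic kernels with decay $p\ge d+3$ were treated in \cite{DRiso}, in a fixed box and without constraint. For the Ohta--Kawasaki energy, minimizers are known to distribute their energy uniformly \cite{ACO}, and to be lamellar for weak coupling \cite{ST} or in thin domains \cite{MS}.

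The closest result to Theorem~\ref{thm:main} is due to Reggiani \cite{Re}, who proved that lamellae are optimal for the Coulomb and Yukawa energies at equal volume fractions, in dimensions $2\le d\le7$. The case $\alpha=1/2$ of \eqref{eq:main} follows from his comparison and is not new. His proof uses a Fourier certificate adapted to stripes of equal widths. To our knowledge, no sharp comparison with stripes on large tori was available for these interactions when $\alpha\ne1/2$.

For the planar liquid drop, Kn\"upfer and Muratov \cite{KM} proved that disks are optimal for small areas, that minimizers do not exist for large areas, and that the conjecture holds for sufficiently small $s$. Frank and Nam \cite{FN} proved existence for all $m\le m_*$. The problem of minimizing the energy per unit volume was studied by Frank and Lieb \cite{FL}. The three-dimensional Coulomb case of the conjecture was recently proved by Chodosh and Gianocca \cite{CG}, using the Euler--Lagrange equation and a capacitary estimate. We are not aware of an earlier proof of Theorem~\ref{thm:drop} beyond small $s$.

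\subsection{General strategy}

Each $N_\lambda$ is a maximum over potentials, so it is bounded from below by exhibiting one. We use potentials with values between two fixed levels, and choose Lagrange multipliers so that the resulting energy density is nonnegative. Taking maxima and minima of potentials then shows that the cost of a set is at most the sum of the costs of its boundary curves, however these are nested. For a single curve we use functions of the distance from it.

This last device is the method of parallel curves of P\'olya \cite{Po} and of Payne and Weinberger \cite{PW}, from whom we also take the comparison with an annulus. Screening each component by its own neutralizing cloud is in the spirit of Lieb and Narnhofer \cite{LN}.

The method of parallel curves is known to lose control when there are many small holes. The main new step is Lemma~\ref{lem:curve}: by displacing the transition layer of the potential, we show that a hole of any size and shape costs strictly less than a straight interface of the same length. This removes every restriction on the topology of the competitors. What remains is one explicit error term for each bubble.

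\section{Notation and preliminary results}

We write $t_+=\max\{t,0\}$, and $B_R$ for the disk of radius $R$. The signed distance $d_D$ from $\partial D$ is negative in $D$. A \emph{Jordan domain} is a bounded subset of $\R^2$ enclosed by a piecewise $C^2$ Jordan curve. We use the following classical fact \cite{SN,PW,Ha}.

\begin{proposition}\label{prop:par}
If $D$ is a Jordan domain with perimeter $P$, then $\mathcal H^1(\{d_D=t\})\le(P+2\pi t)_+$ for a.e.\ $t\in\R$. Hence, by the coarea formula, for every Borel function $\omega\ge0$,
\begin{equation}\label{eq:par}
\int_{\R^2}\omega(d_D)\dd x\le\int_\R\omega(t)\,(P+2\pi t)_+\dd t .
\end{equation}
\end{proposition}

We also recall the following properties of minimizers.

\begin{proposition}\label{prop:reg}\leavevmode
\begin{enumerate}[(i)]
\item Minimizers of $\F$ with prescribed volume fraction exist and are regular.
\item Minimizers of $\E$ with prescribed area are bounded, connected and regular \cite{KM}.
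\item For every $s\in(0,2)$ and $0<m\le m_*$, a minimizer of $\E$ with area $m$ exists \cite{FN}.
\end{enumerate}
\end{proposition}

Statement (i) is standard. By the assumption on $\sigma$, the periodic kernel of $N$ belongs to $L^1(T)$. Thus $N$ is Lipschitz with respect to the $L^1$ distance, and minimizers are almost minimizers of the perimeter, with $C^{1,\gamma}$ boundary \cite[Part III]{Ma}. By the Euler--Lagrange equation their curvature is an affine function of the potential, which is continuous.

\section{The one-dimensional problem}\label{sec:1d}

Fix $\lambda\ge0$ and two half-widths $0<a\le b\le\infty$, and let $\alpha=a/(a+b)$. The case $b=\infty$, $\alpha=0$ is an isolated stripe and is allowed only for $\lambda>0$. For $u\ge0$ set
\[
q_a(u)=\frac{\sinh(\lambda(a-u)_+)}{\sinh(\lambda a)},\qquad \ell_a=\frac{\tanh(\lambda a)}{\lambda},\qquad M_a=\int_0^\infty u\,q_a(u)^2\dd u,
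\]
and similarly with $b$ in place of $a$. Limit values are understood: $q_a=(1-u/a)_+$ and $\ell_a=a$ if $\lambda=0$, while $q_\infty=e^{-\lambda u}$ and $\ell_\infty=1/\lambda$. Define
\begin{equation}\label{eq:pc}
p=\frac{\ell_a\ell_b}{\ell_a+\ell_b},\qquad c=2p^2\int_0^\infty(q_a^2+q_b^2)\dd u,\qquad C_\lambda=4\pi p^2(M_b-M_a).
\end{equation}

\begin{lemma}\label{lem:q}
One has $q_a\le q_b$ and $(1-u/\ell_a)_+\le q_a(u)\le e^{-u/\ell_a}$, and the same two-sided bound holds with $b$ in place of $a$. In particular $C_\lambda\ge0$ and $c\ge\frac23\,p\,\ell_a\ell_b$.
\end{lemma}

\begin{proof}
On $[0,a]$ we have $q_a(u)=\cosh\lambda u-\coth(\lambda a)\sinh\lambda u$, which increases with $a$. The function $q_a$ is convex and log-concave, with $q_a(0)=1$ and $q_a'(0)=-1/\ell_a$. This gives the two-sided bound. Hence $c\ge\frac23p^2(\ell_a+\ell_b)=\frac23p\,\ell_a\ell_b$.
\end{proof}

Let $g$ be a function on $\R$ with
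\[
g'(t)=-p\,q_a(-t)\quad(t\le0),\qquad g'(t)=-p\,q_b(t)\quad(t\ge0).
\]
Since $p/\ell_a+p/\ell_b=1$, we can fix the additive constant so that
\begin{equation}\label{eq:ode}
-g''+\lambda^2g=\chi_{\{t<0\}}-\alpha\qquad\text{on }(-a,b).
\end{equation}
If $\lambda=0$ the constant is free and we take $g(b)=0$. Reflecting $g|_{[-a,b]}$ at its endpoints gives the potential of the stripes $S_{\alpha,\rho}$ with $\rho=1/(a+b)$.

Set $\varphi_+=g(-a)$, $\varphi_*=g(0)$, $\varphi_-=g(b)$, and
\[
W_0(\varphi)=\lambda^2\varphi^2+2\alpha\varphi+\mu_0,\qquad W_1(\varphi)=\lambda^2\varphi^2-2(1-\alpha)\varphi+\mu_1,
\]
where $\mu_0,\mu_1$ are chosen so that $W_0(\varphi_-)=W_1(\varphi_+)=0$. By \eqref{eq:ode}, $W_0'(\varphi_-)=2g''(b^-)\ge0$ and $W_1'(\varphi_+)=2g''(-a^+)\le0$. Since $W_0$ and $W_1$ are convex,
\begin{equation}\label{eq:mono}
\text{on $[\varphi_-,\varphi_+]$,}\quad W_0\ge0\text{ is nondecreasing and }W_1\ge0\text{ is nonincreasing.}
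\end{equation}
Multiplying \eqref{eq:ode} by $g'$ gives $g'^2=W_1(g)$ for $t\le0$ and $g'^2=W_0(g)$ for $t\ge0$. It follows that
\begin{equation}\label{eq:c}
W_0(\varphi)-W_1(\varphi)=2(\varphi-\varphi_*),\qquad c=\int_\R2g'^2\dd t=2\int_{\varphi_-}^{\varphi_+}\sqrt{\min\{W_0,W_1\}}\dd\varphi .
\end{equation}
For $b<\infty$, the energy $N_\lambda$ per unit area of the stripes is the mean value over $(-a,b)$ of $2(\chi_{\{t<0\}}-\alpha)g-g'^2-\lambda^2g^2$. It therefore equals
\begin{equation}\label{eq:n}
n_\lambda(\alpha,\rho)=\alpha\mu_1+(1-\alpha)\mu_0-c\rho .
\end{equation}
The constant in Theorem~\ref{thm:main} is
\begin{equation}\label{eq:C}
C(\alpha,\rho)=\int C_\lambda\dd\sigma(\lambda),\qquad\text{with }a=\frac\alpha\rho,\quad b=\frac{1-\alpha}\rho .
\end{equation}
It is finite because $C_\lambda\le\pi\ell_a^2\ell_b^2$. For $\lambda=0$ one finds
\begin{equation}\label{eq:coul}
n_0(\alpha,\rho)=\frac{\alpha^3\Theta_0}{\rho^2},\qquad C_0=\frac\pi3\,\frac{\alpha^2(1-\alpha)^2(1-2\alpha)}{\rho^4}.
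\end{equation}

\section{Preliminary lemmas}

We keep $\lambda,a,b$ fixed. Let $X$ be either $T$ or $\R^2$. For a measurable set $E\subset X$ and a Lipschitz function $\varphi:X\to[\varphi_-,\varphi_+]$, define
\[
G(E,\varphi)=\int_X|\nabla\varphi|^2+W_{\chi_E}(\varphi)\dd x,\qquad\G(E)=\inf_\varphi G(E,\varphi).
\]
We call $\G(E)$ the \emph{cost} of $E$. Notice that $\G(\emptyset)=\G(X)=0$. If $E\subset T$ has volume fraction $\alpha$, then
\[
N_\lambda(E)=\max_{\varphi\in H^1}\int2(\chi_E-\alpha)\varphi-|\nabla\varphi|^2-\lambda^2\varphi^2\dd x,
\]
and therefore
\begin{equation}\label{eq:dual}
N_\lambda(E)\ \ge\ \mu_1|E|+\mu_0|X\setminus E|-\G(E).
\end{equation}
The same holds for bounded $E\subset\R^2$ when $b=\infty$. In that case $\alpha=\varphi_-=\mu_0=0$, the second term on the right is absent, and $N_\lambda(E)=\int\chi_E(\lambda^2-\Delta)^{-1}\chi_E$.

\begin{lemma}\label{lem:sub}
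For all $E_1,E_2\subset X$, both $\G(E_1\cup E_2)$ and $\G(E_1\cap E_2)$ are at most $\G(E_1)+\G(E_2)$. Moreover, if $\Pi:\R^2\to T$ is the projection and $D\subset\R^2$ is a Jordan domain, then $\G(\Pi D)\le\G(D)$ and $\G(T\setminus\Pi D)\le\G(\R^2\setminus D)$.
\end{lemma}

\begin{proof}
Given $\varphi_1,\varphi_2$, test $E_1\cup E_2$ with $\max\{\varphi_1,\varphi_2\}$. Consider a point where, say, $\varphi_1\ge\varphi_2$. Almost everywhere on this set the gradient of the maximum is $\nabla\varphi_1$. If $\chi_{E_1}\ge\chi_{E_2}$, the integrand is that of $G(E_1,\varphi_1)$. Otherwise it is $|\nabla\varphi_1|^2+W_1(\varphi_1)$, and $W_1(\varphi_1)\le W_1(\varphi_2)$ by \eqref{eq:mono}. In both cases it is bounded by the sum of the two integrands. For the intersection use the minimum and the monotonicity of $W_0$.

For the last statement, apply this pointwise inequality to finitely many lattice translates of a test function and integrate over a fundamental cell. The supremum, respectively the infimum, of all the translates is periodic and Lipschitz, and the bound passes to the limit by lower semicontinuity.
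\end{proof}

The next lemma is the main estimate of the paper.

\begin{lemma}\label{lem:curve}
Let $D\subset\R^2$ be a Jordan domain with perimeter $P$. Then
\[
\G(\R^2\setminus D)<cP\qquad\text{and}\qquad\G(D)<cP+C_\lambda .
\]
\end{lemma}

\begin{proof}
We treat both cases at once. Denote by $i$ and $o$ the half-widths of the phases inside and outside $\partial D$. Thus $(i,o)=(b,a)$ for the set $\R^2\setminus D$, and $(i,o)=(a,b)$ for the set $D$. Write $P=2\pi r$, $\ell=\ell_a$ and $z=r/\ell$.

\textbf{Step 1: $z<2/3$.} Take $\varphi$ constant, equal to $\varphi_+$ in the first case and to $\varphi_-$ in the second. The integrand vanishes outside $D$. By \eqref{eq:c} and Lemma~\ref{lem:q}, in $D$ it equals
\[
2|\varphi-\varphi_*|=2p\int_0^\infty q_o\dd u\le2p\ell_o .
\]
By the isoperimetric inequality the cost is at most $2\pi p\ell_or^2$. This is less than $2\pi cr$, because $c/(p\ell_o)\ge\frac23\ell_i\ge\frac23\ell>r$.

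\textbf{Step 2: $z\ge2/3$.} Let $\theta=\ell/(3z)$, so that $0<\theta\le r$, and set $r'=r-\theta$. We move the transition layer into $D$ by the distance $\theta$. Precisely, with $u=d_D+\theta$, we take $\varphi=g(-u)$ in the first case and $\varphi=g(u)$ in the second.

The integrand equals $2p^2q_i(-u)^2$ where $u<0$, and $2p^2q_o(u)^2$ where $u>\theta$. In the layer $0<u<\theta$ the point lies in the inner phase while $\varphi$ lies on the outer branch of the profile. By \eqref{eq:c}, there the integrand equals
\[
2p^2q_o(u)^2+2|\varphi-\varphi_*|\le2p^2q_o(u)^2+2pu .
\]
Inequality \eqref{eq:par} gives
\begin{align*}
\frac{G}{2\pi}&\le2p^2\int_0^\infty\big[q_o^2\,(r'+u)+q_i^2\,(r'-u)_+\big]\dd u+2p\int_0^\theta u(r'+u)\dd u\\
&=cr-c\theta+2p^2\Big[M_o-\int_0^\infty q_i^2\min\{u,r'\}\dd u\Big]+p\Big(r\theta^2-\frac{\theta^3}3\Big).
\end{align*}
Let
\[
Y=\int_0^\infty q_a^2\,(u-r')_+\dd u\le\frac{\ell^2}4e^{-2r'/\ell}.
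\]
In the first case the last square bracket is at most $Y$, since $q_b\ge q_a$. In the second case it equals $M_b-M_a+Y$. Hence it suffices to prove that
\begin{equation}\label{eq:need}
-\frac cp\,\theta+\frac{p\ell^2}{2}e^{-2r'/\ell}+r\theta^2-\frac{\theta^3}{3}<0 .
\end{equation}
Write $\ell_b=k\ell$, with $k\ge1$. Then $c/p\ge\frac23k\ell^2$ and $p=k\ell/(1+k)\le k\ell/2$. Moreover $r\theta^2-\theta^3/3$ is positive, so it does not decrease when multiplied by $k$. Thus the left-hand side of \eqref{eq:need} is at most
\[
\frac{k\ell^3}{z}\Big[f(z)-\frac19-\frac1{81z^2}\Big],\qquad f(z)=\frac z4\exp\Big(-2z+\frac2{3z}\Big).
\]
The function $f$ is decreasing on $[1/2,\infty)$. For $2/3\le z\le3/4$ we have $f(z)\le f(2/3)<0.12$, while $\frac19+\frac1{81z^2}>0.13$. For $z\ge3/4$ we have $f(z)\le f(3/4)<0.11<\frac19$. This proves \eqref{eq:need}.
\end{proof}

\begin{lemma}\label{lem:wrap}
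Let $b<\infty$, and let $E\subset T$ be a regular set none of whose boundary curves is contractible. Then $G(E,g(d_E))\le c\,\per(E)$.
\end{lemma}

\begin{proof}
The integrand is $\omega(d_E)$, where $\omega=2g'^2$ has compact support and $\int\omega=c$. A boundary curve $\gamma$, of length $P$, lifts to a closed curve in a cylinder $Z=\R^2/\Z v$, and the lift separates the two ends of $Z$. Let $d_\gamma$ be the signed distance from it in $Z$, negative on the side of $E$. We claim that
\begin{equation}\label{eq:cyl}
\int_Z\omega(d_\gamma)\dd x\le cP .
\end{equation}
Take $v$ horizontal and unroll $\gamma$ to a periodic curve in $\R^2$. Consider $k$ consecutive periods, starting and ending at lowest points. Close this arc by two vertical segments and a horizontal one, lying at a fixed depth larger than $2b$ below the curve. The result is a Jordan curve of length $kP+k|v|+O(1)$. Apply \eqref{eq:par} to it, with $\omega(t)$ or $\omega(-t)$ according to the side on which $E$ lies. We get
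\[
k\int_Z\omega(d_\gamma)\dd x+k|v|c-O(1)\le c\,(kP+k|v|)+O(1),
\]
and \eqref{eq:cyl} follows as $k\to\infty$.

Now let $x\in T$ and let $\gamma$ be a boundary curve nearest to $x$. Lifting a shortest segment, we find a point $\tilde x\in Z$ above $x$ with $d_\gamma(\tilde x)=d_E(x)$. Hence $\omega(d_E(x))\le\sum_\gamma\sum_{\tilde x}\omega(d_\gamma(\tilde x))$, where the inner sum runs over all points above $x$. Integrating over $T$ and using \eqref{eq:cyl} proves the lemma.
\end{proof}

\begin{proposition}\label{prop:dec}
Let $b<\infty$ and let $E\subset T$ be regular. Let $D_1,\dots,D_\nu\subset\R^2$ be Jordan domains enclosed by lifts of the outer boundary curves of its bubbles, and let $P_j=\per(D_j)$. Then
\[
\G(E)\le c\Big(\per(E)-\sum_{j=1}^\nu P_j\Big)+\sum_{j=1}^\nu\G(D_j).
\]
The inequality is strict if $\partial E$ contains any other contractible curve.
\end{proposition}

\begin{proof}
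Each contractible boundary curve bounds a unique disk in $T$. Two such disks are nested or disjoint, and they do not meet the noncontractible curves. Let $E_0$ be the set bounded by the noncontractible curves which agrees with $E$ outside the disks; it may be $\emptyset$ or $T$. By Lemma~\ref{lem:wrap}, $\G(E_0)\le c\,\per(E_0)$.

We recover $E$ from $E_0$ by going through the disks in order of decreasing area. We add a disk if $E$ lies on the inner side of its boundary, and remove it otherwise. The disks which are added are exactly $\Pi D_1,\dots,\Pi D_\nu$. By Lemma~\ref{lem:sub}, adding $\Pi D_j$ raises the cost by at most $\G(D_j)$. By Lemmas~\ref{lem:sub} and~\ref{lem:curve}, removing a disk raises it by strictly less than $c$ times its perimeter.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\textbf{Step 1: the inequality.} Take $a=\alpha/\rho$ and $b=(1-\alpha)/\rho$, and fix $\lambda\ge0$. By Proposition~\ref{prop:dec} and Lemma~\ref{lem:curve},
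\[
\G(E)\le c\,\per(E)+C_\lambda\nu(E).
\]
Together with \eqref{eq:dual} and \eqref{eq:n}, this gives
\begin{equation}\label{eq:mainl}
N_\lambda(E)\ge|T|\,n_\lambda(\alpha,\rho)-C_\lambda\nu(E),
\end{equation}
with strict inequality if $\partial E$ contains a contractible curve. Integrating against $\sigma$ we obtain \eqref{eq:main}.

\textbf{Step 2: equality.} Stripes clearly give equality. Conversely, if equality holds in \eqref{eq:main}, then it holds in \eqref{eq:mainl} for some $\lambda$. Hence no boundary curve is contractible. By Lemma~\ref{lem:wrap}, the function $\varphi=g(d_E)$ attains the maximum defining $N_\lambda(E)$. So it solves $-\Delta\varphi+\lambda^2\varphi=\chi_E-\alpha$, and in particular it is of class $C^1$.

Near $\partial E$ the function $d_E$ is $C^2$ and $g'(d_E)\neq0$. Comparing the equation for $\varphi$ with \eqref{eq:ode}, we find $\Delta d_E=0$ there. Thus $\partial E$ consists of disjoint closed geodesics, which are necessarily parallel. A strip of $E$ narrower than $2a$, or a strip of the complement narrower than $2b$, would produce a jump of $\nabla\varphi$ along its middle line. On the other hand the mean widths are exactly $2a$ and $2b$, by the definition of $\alpha$ and $\rho$. Hence all widths take these values, and $E$ lifts to a rigid motion of $S_{\alpha,\rho}$.\qed

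\medskip
Corollary~\ref{cor:dich} follows at once from Theorem~\ref{thm:main} and Proposition~\ref{prop:reg}(i).

\section{Proof of Theorem~\ref{thm:OK}}

In this section $\lambda=0$.

\textbf{Step 1: the lower bound.} Let $a_0=|E|/\per(E)$, and define $H>0$ by $2(1-\alpha)H=3\Theta_*a_0^2$. In Section~\ref{sec:1d} choose $a$ and $b=a(1-\alpha)/\alpha$ so that $\varphi_+=H$. Then $\varphi_-=\mu_0=0$, $\mu_1=3\Theta_*a_0^2$, and
\[
W_0(\varphi)=2\alpha\varphi,\qquad W_1(\varphi)=2(1-\alpha)(H-\varphi).
\]
Set
\[
c_*=\max_{u\ge0}\,(\mu_1u-\Theta_*u^3)=2\Theta_*a_0^3 .
\]
By \eqref{eq:n} and \eqref{eq:coul}, $c=\mu_1a-\Theta_0a^3\le c_*$. We claim that $\G(D)\le c_*P$ for every Jordan domain $D$ with perimeter $P=2\pi r$.

For $\eps\in(0,1]$ let $A=\eps\pi r^2$, and label the circle $\{|x|=y\}$ by $t=\pi(y^2-r^2)/A$. Its squared length is $P^2(1+\eps t)$. Let $\Phi_\eps$ be the radial function which is constant for $t\le-1$, vanishes for $t\ge(1-\alpha)/\alpha$, and satisfies $-2\pi y\,\Phi_\eps'(y)=AQ(t)$ in between. In the annulus $\mathcal A=\{-1<t<(1-\alpha)/\alpha\}$ it solves $-\Delta\Phi_\eps=\chi_{B_r}-\alpha$, with zero normal derivative on the boundary. Therefore
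\[
\int_{\mathcal A}(\chi_{B_r}-\alpha)\Phi_\eps\dd x=\int|\nabla\Phi_\eps|^2\dd x=\Theta_\eps\frac{A^3}{P^2}.
\]
The maximum of $\Phi_\eps$ is continuous in $\eps$ and tends to $0$ as $\eps\to0$. Choose $\eps$ so that this maximum equals $H$; if this is impossible, choose $\eps=1$, in which case $\Phi_1<H$. In both cases the integrand of $G(B_r,\Phi_\eps)$ vanishes a.e.\ outside $\mathcal A$, and
\[
G(B_r,\Phi_\eps)=\mu_1A-\Theta_\eps\frac{A^3}{P^2}\le c_*P .
\]
By \eqref{eq:par}, testing $D$ with $\Phi_\eps((r+d_D)_+)$ costs at most $G(B_r,\Phi_\eps)$. This proves the claim.

Proposition~\ref{prop:dec} now gives $\G(E)\le c_*\per(E)$. By \eqref{eq:dual},
\[
N(E)\ge3\Theta_*a_0^2|E|-2\Theta_*a_0^3\,\per(E)=\Theta_*\frac{|E|^3}{\per(E)^2}.
\]
Since
\begin{equation}\label{eq:opt}
\min_{\rho>0}\Big(J\rho+\frac{\alpha^3\Theta}{\rho^2}\Big)=3\alpha\Big(\frac{J^2\Theta}4\Big)^{1/3}
\end{equation}
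for every $\Theta>0$, and minimizers are regular, the lower bound in \eqref{eq:twosided} follows.

\textbf{Step 2: the upper bound.} The quotient $\per(E)^2N(E)/|E|^3$ is scale invariant, and equals $\Theta_0$ for stripes. We compute it for one disk of area $\alpha$ in the hexagonal torus of area $1$. By Kronecker's limit formula (see e.g.\ \cite{CO}), the zero-mean Green function of this torus has the form
\[
-\frac1{2\pi}\log|x|+\frac{|x|^2}4-\frac1{4\pi}\log\big(2\sqrt3\,\pi^2|\eta_D|^4\big)+w(x).
\]
Here $\eta_D$ is the value of Dedekind's eta function at $e^{i\pi/3}$, $w(0)=0$, and $w$ is harmonic for $|x|$ smaller than the lattice spacing. For $x,y$ in $B_r$, the mean of $\log|x-y|$ is $\log r-\frac14$, the mean of $|x-y|^2$ is $r^2$, and the mean of $w(x-y)$ is $0$. With $\pi r^2=\alpha$, the quotient is thus $\Theta_1+\delta$, where
\[
\delta=\frac32-\log(2\sqrt3\,\pi)+\frac{\pi\sqrt3}6-4\sum_{k\ge1}\log\big(1-(-e^{-\pi\sqrt3})^k\big)=0.00249\ldots<0.0025 .
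\]
Optimizing the scale by \eqref{eq:opt} completes the proof of (i).

\textbf{Step 3: proof of (ii).} The map $\eps\mapsto\Theta_\eps$ is convex, and its derivative at $\eps=1$ is
\[
3(1-\alpha)+(1+2\alpha)\log\alpha .
\]
This expression is increasing on $(0,1/9]$ and negative at $\alpha=1/9$. Hence $\Theta_*=\Theta_1>1.3$ for $\alpha\le1/9$, and $(1+0.0025/1.3)^{1/3}<1.0007$.

\textbf{Step 4: proof of (iii).} The derivative of $\Theta_0-\Theta_1$ with respect to $\alpha$ is $(1-\alpha)(2\alpha-1)/(3\alpha^2)\le0$, and $\Theta_0-\Theta_1=0.00255\ldots$ at $\alpha=0.35$. For $\alpha\le0.35$ we can thus fix $\bar\Theta$ with $\Theta_1+0.0025<\bar\Theta<\Theta_0$.

If $\F(E)\le e(\alpha)+\eta$ with $\eta$ small, then \eqref{eq:twosided} and \eqref{eq:opt} give $\F(E)\le J\rho+\alpha^3\bar\Theta/\rho^2$, where $\rho=\per(E)/|T|$. In other words $N(E)\le|T|\alpha^3\bar\Theta/\rho^2$. By Theorem~\ref{thm:main} and \eqref{eq:coul},
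\[
\frac{\nu(E)}{|T|}\ge\frac{3\alpha(\Theta_0-\bar\Theta)}{\pi(1-\alpha)^2(1-2\alpha)}\,\rho^2 .
\]
Finally $\rho$ is bounded from below, because $\alpha^3\Theta_*/\rho^2\le\F(E)$ by (i).\qed

\section{Proof of Theorem~\ref{thm:drop}}

We now work in $\R^2$ and write $N(E)=\int_E\int_E|x-y|^{-s}$. Let $K_0,K_1$ be the modified Bessel functions, so that $K_0(\lambda|x|)/2\pi$ is the kernel of $(\lambda^2-\Delta)^{-1}$. We use the Mellin transforms \cite[6.561.16, 6.576.4]{GRy}
\[
\int_0^\infty K_0(\lambda)\lambda^{s-1}\dd\lambda=2^{s-2}\Gamma(s/2)^2,\qquad
\int_0^\infty K_0(\lambda)^2\lambda^{s-1}\dd\lambda=\frac{2^{s-3}\Gamma(s/2)^4}{\Gamma(s)} .
\]
The first one gives $N=\int N_\lambda\dd\sigma$, with $\dd\sigma=2^{3-s}\pi\,\Gamma(s/2)^{-2}\lambda^{s-1}\dd\lambda$. Set
\[
\beta=1-\frac s2,\qquad n_R=\frac{N(B_R)}{\pi R^2},\qquad\kappa=\sum_{k\ge1}\frac{1-(1-s)^2}{(2k+1)^2-(1-s)^2}.
\]
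The $k$-th term of the series is at most $(2k+1)^{-2}$, and also at most $s(2-s)/(4k(k+1))$. Hence
\begin{equation}\label{eq:kappa}
0<\kappa\le\frac{\pi^2}8-1,\qquad\kappa\le\beta(1-\beta).
\end{equation}
Both parts of the theorem follow from one inequality.

\begin{proposition}\label{prop:drop}
Let $0<s<2$, and let $E\subset\R^2$ be bounded, connected and regular, with $|E|\ge\pi R^2$. Then
\begin{equation}\label{eq:drop}
N(E)\ge N(B_R)+\Lambda_R\,\big(|E|-\pi R^2\big)-I_R\,\big(\per(E)-2\pi R\big),
\end{equation}
where $\Lambda_R=(1+\beta)(1+\kappa)\,n_R$ and $I_R=(1+\beta)\,\kappa\,n_RR$.
\end{proposition}

\begin{proof}
\textbf{Step 1: a single $\lambda>0$.} Let $\Phi=(\lambda^2-\Delta)^{-1}\chi_{B_R}$, regarded as a function of the radius $y$. It decreases from $\Phi(0)=(1-\lambda RK_1(\lambda R))/\lambda^2$ to $0$. In Section~\ref{sec:1d} take $b=\infty$, and define $a$ by $e^{-\lambda a}=\lambda RK_1(\lambda R)\in(0,1)$. Then $\varphi_+=(1-e^{-\lambda a})/\lambda^2=\Phi(0)$ and
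\[
\mu_1=\frac{1-(\lambda R)^2K_1(\lambda R)^2}{\lambda^2}.
\]
Let $\omega(y)=\Phi'^2+W(\Phi)$, where $W=W_1$ for $y<R$ and $W=W_0$ for $y>R$, and set $I=\int_0^\infty\omega\dd y$. Since $\omega\ge2|\Phi'|\sqrt{\min\{W_0,W_1\}(\Phi)}$, formula \eqref{eq:c} gives $c\le I$.

The equation $\Phi''+\Phi'/y=W'(\Phi)/2$ implies that $\big(y(\Phi'^2-W(\Phi))\big)'=-\omega$ for $y\ne R$. Integrating and taking the jump at $y=R$ into account, we get
\begin{equation}\label{eq:I}
I=R\,(W_1-W_0)(\Phi(R))=R\,\big(\mu_1-2\Phi(R)\big).
\end{equation}

The set $E$ is a Jordan domain $D$ from which finitely many Jordan domains are removed. Its outer perimeter $P=\per(D)$ is at least $2\pi R$, by the isoperimetric inequality. Testing $D$ with $\Phi((R+d_D)_+)$ and using \eqref{eq:par},
\[
\G(D)\le\int_0^\infty\omega(y)\big(2\pi y+P-2\pi R\big)\dd y=\mu_1\pi R^2-N_\lambda(B_R)+I(P-2\pi R).
\]
By Lemmas~\ref{lem:sub} and~\ref{lem:curve}, the holes add at most $c(\per(E)-P)\le I(\per(E)-P)$ to the cost. Hence \eqref{eq:dual} gives
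\[
N_\lambda(E)\ge N_\lambda(B_R)+\mu_1\big(|E|-\pi R^2\big)-I\big(\per(E)-2\pi R\big).
\]

\textbf{Step 2: integration in $\lambda$.} Let $V$ be the value on $\partial B_R$ of the Riesz potential of $B_R$. By Step~1 and \eqref{eq:I}, inequality \eqref{eq:drop} holds with the coefficients $\Lambda=\int\mu_1\dd\sigma$ and $R(\Lambda-2V)$. It remains to compute them.

Since $N(B_R)$ is proportional to $R^{4-s}$ and has derivative $4\pi RV$, we have $2V=(1+\beta)n_R$. It therefore suffices to show that $\Lambda/(2V)=1+\kappa$, and by scaling we may take $R=1$. Polar coordinates centred at a boundary point give
\[
V=\frac1{2-s}\int_{-\pi/2}^{\pi/2}(2\cos\vartheta)^{2-s}\dd\vartheta=\frac{\pi\,\Gamma(3-s)}{(2-s)\,\Gamma(2-s/2)^2}.
\]
Using $(\lambda^2K_1^2)'=\lambda^2(K_0^2)'$ and integrating by parts twice,
\[
\int_0^\infty(1-\lambda^2K_1^2)\lambda^{s-3}\dd\lambda=\frac s{2-s}\int_0^\infty K_0^2\lambda^{s-1}\dd\lambda,
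\qquad\text{so}\qquad\Lambda=\frac{\pi s\,\Gamma(s/2)^2}{(2-s)\,\Gamma(s)} .
\]
Put $u=1-s$. The reflection formula for $\Gamma$ and the partial fraction expansion of the tangent give
\[
\frac\Lambda{2V}=(1-u^2)\,\frac{\pi\tan(\pi u/2)}{4u}=\sum_{k\ge0}\frac{1-u^2}{(2k+1)^2-u^2}=1+\kappa,
\]
where the case $u=0$ is understood as a limit.
\end{proof}

Let $f(m)$ be the energy $\E$ per unit area of the disk of area $m$. Then $f(m)=c_1m^{-1/2}+c_2m^\beta$ with $c_1,c_2>0$, so $f$ strictly decreases to its minimum and then strictly increases. The threshold $m_*$ is characterized by $f(m_*/2)=f(m_*)$. In particular $f'>0$ on $[m_*,\infty)$, and $f\le f(m_*)$ on $[m_*/2,m_*]$.

\begin{proof}[Proof of Theorem~\ref{thm:drop}(i)]
Let $E$ be bounded, connected and regular, and choose $R=2|E|/\per(E)$. By the isoperimetric inequality $|E|\ge\pi R^2$, with equality only for disks. Moreover $\per(E)-2\pi R=\frac2R(|E|-\pi R^2)$. Thus \eqref{eq:drop} and \eqref{eq:kappa} give
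\[
N(E)-n_R|E|\ \ge\ \big(\beta-(1+\beta)\kappa\big)\,n_R\,\big(|E|-\pi R^2\big)\ \ge\ \beta^3n_R\,\big(|E|-\pi R^2\big).
\]
Hence $\E(E)/|E|\ge2/R+n_R=f(\pi R^2)\ge\min f$, with equality only for disks of the optimal area.

The energy of a bounded regular set is at least the sum of the energies of its components. By approximation, $\E(E)\ge|E|\min f$ for every set of finite area. A set which gives equality is a minimizer for its own area. By Proposition~\ref{prop:reg}(ii) it is bounded, connected and regular, and so it is an optimal disk.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:drop}(ii)]
Now $\beta\in[1/2,1)$. Let $\pi R_*^2=m_*$. The equation $f(m_*/2)=f(m_*)$ reads $(1-2^{-\beta})\,n_{R_*}R_*=2(\sqrt2-1)$. By \eqref{eq:kappa},
\[
I_{R_*}\le2(\sqrt2-1)\Big(\frac{\pi^2}8-1\Big)\frac{1+\beta}{1-2^{-\beta}}<0.194\,\frac{1+\beta}{1-2^{-\beta}}<1 .
\]
The last inequality holds because $1-2^{-\beta}-0.194(1+\beta)$ is concave in $\beta$ and positive at $\beta=1/2$ and $\beta=1$. Since $I_R$ is proportional to $R^{3-s}$, there is $R_1>R_*$ with $I_{R_1}=1$. Put $m_1=\pi R_1^2$.

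Let $E$ be a minimizer with area $m$. It is bounded, connected and regular, so \eqref{eq:drop} gives, whenever $\pi R^2\le m$,
\begin{equation}\label{eq:last}
\E(E)\ge\E(B_R)+\Lambda_R(m-\pi R^2)+(1-I_R)\big(\per(E)-2\pi R\big).
\end{equation}

Suppose $m\le m_*$. A minimizer exists by Proposition~\ref{prop:reg}(iii). Take $\pi R^2=m$ in \eqref{eq:last}. As $I_R<1$, minimality forces $\per(E)=2\pi R$, so $E$ is a disk.

Suppose $m>m_*$, and let $k=\lceil m/m_*\rceil$. Then $m/k\in[m_*/2,m_*]$. Comparing with $k$ equal disks placed far apart, we find that a minimizer would satisfy
\begin{equation}\label{eq:split}
\E(E)\le mf(m/k)\le mf(m_*).
\end{equation}
If $m\le m_1$, then \eqref{eq:last} with $\pi R^2=m$ gives $\E(E)\ge mf(m)>mf(m_*)$, which contradicts \eqref{eq:split}. If $m>m_1$, take $R=R_1$. Since $I_{R_1}=1$,
\[
\Lambda_{R_1}=(1+\beta)n_{R_1}+\frac1{R_1}=f(m_1)+m_1f'(m_1)>f(m_1).
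\]
Then \eqref{eq:last} gives $\E(E)>mf(m_1)>mf(m_*)$, again contradicting \eqref{eq:split}. Hence no minimizer exists.
\end{proof}

\end{document}
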